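\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assum}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\hV}{\widehat V}

\begin{document}

\title[Curl of the 2D GFF from weak to strong coupling]{A Brownian particle in the curl of the 2D GFF from weak to strong coupling: second-order diffusivity and the exact rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

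\begin{abstract}
We consider the equation $dX_t=\lambda\omega^\eps(X_t)dt+\nu dB_t$ in $\R^2$, where $\omega^\eps$ is the curl of the Gaussian Free Field (GFF) mollified at scale $\eps$. We prove a quenched invariance principle which holds uniformly from the weak coupling regime $\lambda=\hat\lambda/\sqrt{\log(1/\eps)}$ up to any fixed coupling. We find the exact size of the total variation distance between the quenched law of $X_t$ and the Gaussian law, and we identify the fluctuations of the heat kernel. We also expand the squared diffusivity up to $o(1)$. At fixed coupling the expansion reads
$$\bE|X_t|^2=4\sqrt\pi\,\lambda t\,\big(\log t-\tfrac12\log\log t+C+o(1)\big)^{1/2}.$$
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The model and motivations}
Let $\xi$ be the GFF on $\R^2$ with covariance $-2\pi\log|x-y|$, and let $\omega^\eps=\nabla^\perp\rho_\eps*\xi$ for a mollifier $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$. This paper concerns the solution of
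\begin{equation}\label{sde}
dX_t=\lambda\,\omega^\eps(X_t)\,dt+\nu\,dB_t,\qquad X_0=0,
\end{equation}
where $\lambda,\nu>0$ and $B$ is an independent standard Brownian motion. The drift is critical under diffusive scaling, and two regimes have been studied.

In the \emph{weak coupling regime}, $\lambda=\hat\lambda/\sqrt{\log(1/\eps)}$ and $\eps\to0$. Using the Fock space method of \cite{CET}, Yang and Yang \cite{YY} proved that $X$ converges under the annealed law to a Brownian motion with generator $D_*\Delta$, where $D_*=(2\pi\hat\lambda^2+\nu^4/4)^{1/2}$. Their theorem gives no rate and does not apply to a fixed environment.

In the \emph{strong coupling regime}, $\lambda$ and $\eps$ are fixed and $t\to\infty$. Superdiffusivity was proved in \cite{TV}. The order $t\sqrt{\log t}$ of the second moment was obtained in \cite{CHT} up to powers of $\log\log t$. It was then obtained in \cite{CMOW} up to a constant factor, which is $1+O(\lambda/\nu^2)$ for small coupling; see also \cite{MOW}. The strongest result known to us is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. For a general class of critical drifts at fixed coupling, they prove a quenched invariance principle. They show that the quenched second moment is $ct\sqrt{\log t}+O(t(\log t)^{1/4+\delta})$ with an explicit $c$. They also homogenize the Dirichlet problem at any rate $|\log\eps|^{-\alpha}$ with $\alpha<\frac12$, and they expect the exponent $\frac12$ to be sharp.

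Here we treat both regimes, and all those in between, by one argument. We determine the true size of the correction to the second moment and of the distance to the Gaussian law.

\subsection{Main results and ideas of proofs}
The mollifier is the one used in \cite{YY}.
\begin{assum}
The function $\rho\in\mathcal S(\R^2)$ is real and radial, $\int\rho=1$, and $\hat\rho$ is supported in the unit ball.
\end{assum}
Put $\hV=\hat\rho^{\,2}$ and $\hV_\eps=\hV(\eps\,\cdot)$, so that
\[
\E[\omega^\eps(x)\otimes\omega^\eps(y)]=\int\hV_\eps(q)\,\frac{q^\perp\otimes q^\perp}{|q|^2}\,e^{iq\cdot(x-y)}dq .
\]
We write $\E$ for the expectation over the environment, $E^\omega$ for the quenched expectation, and $\bE=\E E^\omega$. The results are stated in terms of
\[
\kappa=\frac{\nu^2}{2\lambda},\qquad \tau=\frac{\nu^2t}{2\eps^2},\qquad N=\sqrt{\kappa^2+\pi\log(1+\tau)},\qquad \cD=\frac{\bE|X_t|^2}{4\lambda t}.
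\]
Thus $N\asymp\sqrt{\log(1/\eps)}$ at weak coupling and $N\asymp\sqrt{\log t}$ at strong coupling. \emph{We fix an arbitrary $\kappa_0>0$. All statements are uniform in $\kappa\ge\kappa_0$, and inequalities are asserted for $N$ sufficiently large.}

The first result concerns the diffusivity.
\begin{theorem}\label{T1}
There is a function $\mathfrak c:(0,\infty)\to\R$, bounded on $[\kappa_0,\infty)$, such that as $\tau\to\infty$,
\begin{equation}\label{main}
\cD^2+\pi\log\frac{\cD}{\kappa}=\kappa^2+\pi\log\tau+\mathfrak c(\kappa)+o(1).
\end{equation}
With $\gamma$ denoting Euler's constant,
\[
\mathfrak c_\infty:=\lim_{\kappa\to\infty}\mathfrak c(\kappa)=\pi(\gamma-1)+\lim_{a\to0}\Big(\int\frac{\hV(q)\,dq}{a+|q|^2}+\pi\log a\Big).
\]
The quenched second moment satisfies
\begin{equation}\label{qmsd}
\E\Big|\frac{E^\omega|X_t|^2}{4\lambda t}-\cD\Big|\lesssim\frac1N .
\end{equation}
\end{theorem}
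\begin{remark}
At weak coupling, \eqref{main} gives
\[
\bE|X_t|^2=4D_*t+\frac{2\hat\lambda^2t}{D_*\log(1/\eps)}\Big(\pi\log\frac{\nu^4t}{4D_*}+\mathfrak c_\infty+o(1)\Big).
\]
At strong coupling it gives the formula in the abstract. Together with \eqref{qmsd} it shows that, in $L^1$ of the environment,
\[
\frac{E^\omega|X_t|^2}{4\sqrt\pi\lambda t}=\sqrt{\log t}-\frac{\log\log t}{4\sqrt{\log t}}+O\Big(\frac1{\sqrt{\log t}}\Big).
\]
\end{remark}

The second result is the quenched invariance principle.
\begin{theorem}\label{T2}
Let $d$ be the L\'evy--Prokhorov distance on $C([0,1],\R^2)$ between the Wiener measure and the quenched law of $\big((2\lambda\cD t)^{-1/2}X_{ut}\big)_{u\in[0,1]}$. Then $\E[d^m]^{1/m}\lesssim_{m,\eta}N^{-1/3+\eta}$ for all $m\ge1$ and $\eta>0$.
\end{theorem}
In particular, the limit theorem of \cite{YY} holds for the quenched law, in probability. By the Borel--Cantelli lemma it holds almost surely along every sequence with $\log(1/\eps_j)\ge j^a$ for some $a>0$.

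At a single time we obtain the exact rate. Let $p_t$ be the quenched density of $X_t$. Let $p^0_\sigma$, $\sigma>0$, be the heat kernel of $\lambda\cD\Delta$, and let $h_\sigma$ be that of $\Delta$. Define Gaussian fields $p^1$ and $Z$, vanishing at time zero, by
\[
\partial_\sigma p^1=\lambda\cD\Delta p^1-\lambda\omega^\eps\cdot\nabla p^0,\qquad
\partial_\sigma Z=\Delta Z-\nabla^\perp\xi\cdot\nabla h .
\]
Lemma \ref{A2} shows that $Z_1$ is a well-defined, nonzero random element of $L^1(\R^2)$.
\begin{theorem}\label{T3}
For all $m\ge1$ and $\eta>0$,
\[
\E\big[\|p_t-p^0_t\|_{L^1}^m\big]^{1/m}\lesssim_{m,\eta}N^{-1+\eta},\qquad
\E\|p_t-p^0_t-p^1_t\|_{L^1}\lesssim_\eta N^{-2+\eta}.
\]
Let $\ell=\sqrt{\lambda\cD t}$. As $\tau\to\infty$, the function $N\ell^2(p_t-p_t^0)(\ell\,\cdot)$ converges in law in $L^1(\R^2)$ to $Z_1$, and
\[
N\,\E\|p_t-p_t^0\|_{L^1}\longrightarrow\E\|Z_1\|_{L^1}\in(0,\infty).
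\]
\end{theorem}
\begin{remark}
Our method needs a Gaussian drift and dimension two, while \cite{ABK} needs neither. We do not compute $\mathfrak c(\kappa)$ for finite $\kappa$, and we claim no uniformity as $\kappa\to0$. We do not claim that the exponent $\frac13$ in Theorem \ref{T2} is optimal.
\end{remark}

We now describe the proof. Let $G$ be the quenched resolvent, and let $w=GF$ and $v=G^*f$. The Malliavin derivative of $\int fw$ is the divergence-free part of $v\nabla w$, so the gradient may be moved from $w$ to $v$. The energy of $v$ is of order $1/N$, up to logarithms. Hence a \emph{uniform} bound on $w-\E w$ yields a \emph{pointwise} moment bound which is better by a factor $N^{-1/2}$. Pointwise bounds extend to circles by the energy estimate, and from circles to discs by the maximum principle. The gain can therefore be iterated. This leads to the first two terms of the Wiener chaos expansion of $G$, and then to a differential equation for the diffusivity as a function of the resolvent parameter.

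Several ingredients are borrowed. The use of Poincar\'e inequalities in homogenization follows \cite{GO}. The notation $\prec$ and self-improving resolvent bounds come from random matrix theory \cite{EKY}, and Gaussian concentration is applied to resolvents of the Anderson model in \cite{BDH}. Passing from curves to planar domains by the maximum principle is classical; see \cite{BB} for random walks. Proposition \ref{lip} is a large-scale Lipschitz estimate in the spirit of \cite{AL,ABK}. Reaching large coupling by comparison with small coupling is an idea of \cite{CMOW}. Formal higher-loop expansions for such models appear in the physics literature, for example in \cite{HK}, and we claim no novelty for the formal diagram computation.

\textbf{Organization of the paper:} Section \ref{S2} collects energy identities and Gaussian inequalities. Section \ref{S3} expands the resolvent under an a priori hypothesis. In Section \ref{S4} we remove this hypothesis and prove \eqref{main}. Section \ref{S5} contains the proofs of the quenched statements. Explicit integrals are evaluated in the appendix.

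\textbf{Notations:} Implicit constants may depend on $\rho$ and $\kappa_0$. We write $|\cdot|_q$ for the norm of $L^q(\R^2)$ and $\|Y\|_m=\E[|Y|^m]^{1/m}$. We set $e_k(x)=e^{ik\cdot x}$, $q^\perp=(q_2,-q_1)$, $q^\circ=q/|q|$, $p\times q=p_1q_2-p_2q_1$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Leray projection is denoted by $\Pi$. We fix a radial $f\in\mathcal S(\R^2)$ with $\mathbf 1_{B_{1/2}}\le\hat f\le\mathbf 1_{B_1}$, and put $f_K=K^2f(K\cdot)$, $u_{\le K}=f_K*u$ and $u_{>K}=u-u_{\le K}$.

\section{Preliminaries}\label{S2}
This section contains the estimates which hold for all values of the parameters. After a linear time change we may take $\lambda=1$. With $b=\omega^\eps$, the generator is $\cL=\kappa\Delta+\cA$, where $\cA=b\cdot\nabla$. Let $P_t$ be its semigroup and $G=G_\mu=(\mu-\cL)^{-1}$. A star denotes the corresponding object for $-b$. Thus $G^*$ is the adjoint of $G$ and has the same law. Let $T$ be an independent exponential time of rate $\mu$, and set
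\[
N=N_\mu=\Big(\kappa^2+\pi\log\big(1+\tfrac{\kappa}{\eps^2\mu}\big)\Big)^{1/2},\qquad D(\mu)=\frac\mu4\,\bE|X_T|^2 .
\]
For $\mu=1/t$ this is the $N$ of the introduction. A dilation of space replaces $(\eps,\mu)$ by $(\eps/\ell,\ell^2\mu)$ and preserves $\kappa$, $N$ and $D(\mu)$.

Almost surely, $b$ and its derivatives grow more slowly than any power. By interior elliptic estimates, $G$ therefore preserves the Schwartz class and the class of smooth functions with polynomially bounded derivatives. This justifies the integrations by parts below.

\subsection{Energy estimates}
We use three standard facts. First, since $b$ is divergence-free, Nash's argument \cite{Nash} bounds the transition density by $C/(\kappa t)$, with $C$ universal. Second, the environment seen from the particle is stationary \cite[Lemma 2.1]{YY}. Hence $\|P_tY(0)\|_m\le\|Y(0)\|_m$ for stationary fields $Y$. Third, the It\^o trick \cite[Lemma 2.4]{YY} bounds the annealed $L^m$ norm of $\int_0^tb(X_\sigma)d\sigma$ by $C_m(t^{1/2}+t\mu^{1/2})\big(\int\hV_\eps(q)(\mu+\kappa|q|^2)^{-1}dq\big)^{1/2}$. A time change shows that $C_m$ does not depend on $\kappa$. Consequently
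\begin{equation}\label{ito}
\bE[|X_t|^m]^{1/m}\lesssim_m N(t^{1/2}+t\mu^{1/2}).
\end{equation}

We say that a field $w$ has \emph{type} $k$ if $e_{-k}w$ is stationary. For such a field, translating the kernel of $G$ gives
\begin{equation}\label{dual}
\E\,Gw(0)=\E\big[\overline{G^*e_k}\;w\big].
\end{equation}
Define the annealed symbol $g$, the self-energy $\Sigma$ and the centered field $\theta_k$ of type $k$ by
\[
g_\mu(k)=\E\,G_\mu e_k(0)=\frac1{\mu+\Sigma_\mu(k)},\qquad G_\mu e_k=g_\mu(k)\,(e_k+\theta_{k,\mu}).
\]
We usually drop the index $\mu$. By rotation invariance $g$ is real and radial, and by \eqref{en} below it is positive.

\begin{lemma}\label{basic}
The following relations hold, the fourth one for $|k|^2N^2\le c\mu$ with $c$ small:
\begin{gather}
\mu\|Ge_k\|_2^2+\kappa\|\nabla Ge_k\|_2^2=g(k),\label{en}\\
|\partial_\mu g(k)|\le\|Ge_k\|_2^2,\qquad \partial_\mu\Sigma(k)=\E\big[\overline{\theta_k^*}\,\theta_k\big],\label{der}\\
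\kappa\le|k|^{-2}\Sigma(k),\ D(\mu)\le\kappa+C\kappa^{-1}\log\big(1+\tfrac\kappa{\eps^2\mu}\big)\lesssim N^2,\label{crude}\\
\big|\Sigma(k)-D(\mu)|k|^2\big|+\mu\big|\partial_\mu\Sigma(k)-D'(\mu)|k|^2\big|\lesssim|k|^4N^4/\mu,\label{taylor}\\
\int_{|k|>K}|Ge_k(0)|^2dk\lesssim\frac1{K\sqrt\mu}.\label{high}
\end{gather}
If $g$ and $\tilde g$ correspond to two values $\kappa,\tilde\kappa\in[\kappa_0,\kappa_1]$, then $g\le4(\kappa_1/\kappa_0)\tilde g$.
\end{lemma}
\begin{proof}
Let $w=Ge_k$. The field $\cL|w|^2=2\kappa|\nabla w|^2+2\operatorname{Re}\bar w(\mu w-e_k)$ is the divergence of a stationary field. It is therefore centered, which is \eqref{en}. Since $\partial_\mu G=-G^2$, \eqref{dual} gives $-\partial_\mu g=\E[\overline{G^*e_k}Ge_k]=g^2(1+\E[\overline{\theta^*_k}\theta_k])$. This proves \eqref{der}.

Jensen's inequality in \eqref{en} gives $(\mu+\kappa|k|^2)g^2\le g$. Testing the equation for $w$ with $e_k$ gives $1=\E[\overline{(\mu+\kappa|k|^2+\cA)e_k}\,w]$. By the Cauchy--Schwarz inequality in the energy norm of \eqref{en},
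\[
\frac1{g(k)}\le\mu+\kappa|k|^2+|k|^2\int\frac{\hV_\eps(q)\,dq}{\mu+\kappa|k+q|^2}.
\]
This proves \eqref{crude} for $\Sigma$. Next, $\mu g(k)=\int_0^\infty\mu e^{-\mu t}\,\bE\cos(k\cdot X_t)\,dt=1-|k|^2D(\mu)/\mu+\mathcal R$. By \eqref{ito} we have $D+\mu|D'|\lesssim N^2$ and $|\mathcal R|+\mu|\partial_\mu\mathcal R|\lesssim|k|^4N^4/\mu^2$. This gives \eqref{taylor}, and letting $k\to0$ gives \eqref{crude} for $D$.

For \eqref{high}, write $G(0,\cdot)=\int_0^ae^{-\mu t}p_t\,dt+e^{-\mu a}G^*p_a$. Nash's bound gives $|p_t|_2^2\lesssim1/t$, so the first term has squared $L^2$ norm $O(a)$. Moreover $\kappa|\nabla G^*p_a|_2^2\le|p_a|_2^2/\mu$. By Plancherel's theorem, the integral in \eqref{high} is $O(a+1/(K^2a\mu))$. Take $a=1/(K\sqrt\mu)$.

Finally, let $\tilde w$ correspond to $\tilde\kappa$. Test the equation for each of $w,\tilde w$ with the other one and add. The drift terms cancel, so
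\[
g+\tilde g=2\mu\,\E[\overline{\tilde w}w]+(\kappa+\tilde\kappa)\,\E[\overline{\nabla\tilde w}\cdot\nabla w]\le2\sqrt{\kappa_1/\kappa_0}\,\sqrt{g\tilde g}.\qedhere
\]
\end{proof}

\subsection{Gaussian inequalities}
We realize $b$ as $2\pi\rho_\eps*\Pi W$, where $W$ is a vector white noise. Let $Y$ be a functional of $W$ which is Lipschitz along $L^2$ directions. Then $Y$ has Gaussian tails around its median, on the scale of its Lipschitz constant. Moreover, for $m\ge2$, $\|Y-\E Y\|_m$ is at most $C_m$ times the $L^m$ norm of the length of its Malliavin derivative. See \cite{Bog} for both facts. We also use Wente's inequality \cite{Wente,CLMS}:
\[
|\Pi(v\nabla w)|_2=\|\nabla^\perp v\cdot\nabla w\|_{\dot H^{-1}(\R^2)}\lesssim|\nabla v|_2|\nabla w|_2 .
\]

\begin{lemma}\label{gauss}
Let $\varphi\in\mathcal S(\R^2)$ be real, let $v=G^*\varphi$, and let $Q=\int\varphi v=\mu|v|_2^2+\kappa|\nabla v|_2^2$. Then
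\begin{equation}\label{Q}
\|Q\|_m\lesssim_m\E Q=(2\pi)^{-2}\int g|\hat\varphi|^2 .
\end{equation}
If $F$ is deterministic and bounded, $w=GF$ and $Y=\int\varphi w$, then
\begin{equation}\label{poin}
\|Y-\E Y\|_m\lesssim_m\big\||\Pi(v\nabla w)|_2\big\|_m .
\end{equation}
\end{lemma}
\begin{proof}
By the resolvent identity, the variation of $Y$ in a direction $\delta b$ is $\int v\,\delta b\cdot\nabla w$. The Malliavin derivative of $Y$ is thus $2\pi\rho_\eps*\Pi(v\nabla w)$. Since $\Pi$ annihilates gradients,
\begin{equation}\label{swap}
\Pi(v\nabla w)=-\Pi(w\nabla v).
\end{equation}
Hence $Y$ is Lipschitz and \eqref{poin} follows.

Now take $F=\varphi\neq0$, so that $Y=Q>0$. Both $\kappa|\nabla v|_2^2$ and $\kappa|\nabla w|_2^2$ are at most $Q$. By Wente's inequality, $\log Q$ is Lipschitz with constant $C/\kappa_0$. Therefore $\|Q\|_m$ is at most $C_m$ times the median of $Q$, and the median is at most $2\E Q$.
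\end{proof}

\section{Estimates for the solutions to generator equations}\label{S3}
In this section we expand $G_\mu$ under the following hypothesis, with a fixed constant $C_0$:
\begin{equation}\label{H}\tag{H}
C_0^{-1}\le g_s(p)\,(s+N_s|p|^2)\le C_0\qquad\text{for all } s\ge\mu\text{ and }|p|\le N_s\sqrt s .
\end{equation}
Proposition \ref{remove} will show that it always holds.

By dilation, \emph{we choose the unit of length so that $\mu=N$}. Then $\log(2+1/\eps)\lesssim N^2$. A positive deterministic quantity is \emph{polynomial} if it lies in $[N^{-A},N^A]$ for a fixed $A$. We write $Y\prec\Theta$, or $Y=O_\prec(\Theta)$, if for all $m\ge1$ and $\eta>0$ we have $\|Y\|_m\le CN^\eta\Theta$ whenever $N\ge C$. Here $C$ depends only on $m,\eta,\rho,\kappa_0,C_0$ and the exponents $A$ involved. In particular, these bounds are uniform in the spatial variables. We call $Y$ \emph{negligible} if $Y\prec N^{-A}$ for every $A$. The relation $\prec$ is stable under products, and under maxima over polynomially many variables.

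If $s\ge\mu$ is polynomial, then $0\le N^2-N_s^2\lesssim\log N$, and \eqref{H} also holds at $s$. So each estimate for $G_\mu$ gives one for $G_s$, with the unit of length replaced by $L_s=\sqrt{N/s}$.

\subsection{A priori bounds}
\begin{lemma}\label{apriori}
Let $K\ge1$ be polynomial and $v=G^*f_K$. Then, for some $A$,
\[
\int_{|p|\le K}g\prec N^{-1},\quad |v|_2\prec N^{-1},\quad|\nabla v|_2\prec N^{-1/2},\quad |\langle x\rangle^{1/2}v|_2+|\langle x\rangle^{1/2}\nabla v|_2\prec N^A .
\]
\end{lemma}
\begin{proof}
Let $s\ge\mu$ be polynomial. Use \eqref{en} and \eqref{H} for $|p|\le N_s\sqrt s$, and \eqref{high} for larger $p$. This gives $\int\|G_se_p\|_2^2\,dp\lesssim\log N/(sN)$. Integrate the first bound of \eqref{der} from $\mu$ to $s_1=\mu+NK^2$, and use $g_{s_1}\le1/s_1$. This proves the first claim. The next two follow from \eqref{Q}.

Write $b=\nabla^\perp\psi$ with $\psi(0)=0$. The field $\psi(\eps\,\cdot)$ has a fixed law, a smooth stationary gradient and logarithmically growing variance. So $\sup_x|\psi(x)|/\log(2+|x|/\eps)$ has bounded moments, and $\sup_x\langle x\rangle^{-1/2}|\psi(x)|\prec N^2$. Testing $\mu v-\kappa\Delta v-\nabla\cdot(\psi\nabla^\perp v)=f_K$ with $\langle x\rangle v$ gives
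\[
\int\langle x\rangle(\mu v^2+\kappa|\nabla v|^2)\le\int\langle x\rangle|f_Kv|+\int(\kappa+|\psi|)|v||\nabla v| .
\]
The last claim follows by Young's inequality.
\end{proof}

\begin{lemma}\label{weight}
Let $a\le1$ and $\Theta$ be polynomial. Let $Y$ and $h$ be random fields such that $\sup_{B_a(x)}|Y|\prec\Lambda$ for all $x$, and $|\langle x\rangle^{1/2}h|_2\prec N^A$. If $\||h|_2\|_m\prec\Theta$ for a given $m$, then $\||Yh|_2\|_m\prec\Lambda\Theta$.
\end{lemma}
\begin{proof}
Fix $\delta\in(0,\frac12)$ and let $S=\sup_x\langle x\rangle^{-\delta}|Y(x)|$. Cover the plane by a lattice of balls of radius $a$ and sum high moments over these balls. This gives $S\prec\Lambda$. Moreover,
$|Yh|_2\le S\,|h|_2^{1-2\delta}\,|\langle x\rangle^{1/2}h|_2^{2\delta}$.
Apply H\"older's inequality and take $\delta$ arbitrarily small.
\end{proof}

We call a deterministic function $F=\int e_p\,\mathfrak m(dp)$ \emph{tame} if the complex measure $\mathfrak m$ has total variation at most $N^A$. By \eqref{en}, $w=GF$ then satisfies
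\begin{equation}\label{tame}
|w|_\infty+|\cL w|_\infty+\|\nabla w(x)\|_2\lesssim N^A,\qquad \|w_{>K}(x)\|_m\lesssim N^AK^{-2/m}\quad(m\ge2).
\end{equation}
The second bound follows from the first by interpolation between $L^2$ and $L^\infty$.

\begin{lemma}\label{maxp}
Let $F$ be tame with exponent $A$, and let $w=GF$. Let $a\le1$ and $\Lambda$ be polynomial, and let $c$ be a random variable. If $w(y)-c\prec\Lambda$ for all $y\in\partial B_a(x)$, then $\sup_{B_a(x)}|w-c|\prec\Lambda+N^Aa^2$.
\end{lemma}
\begin{proof}
Fix $m\ge2$ and cut the circle into $n$ equal arcs. Let $O$ be the largest oscillation of $w$ on an arc. Then $O^2\le\frac{2\pi a}n\int_{\partial B_a(x)}|\nabla w|^2$ and $O\lesssim N^A$. Hence $\|O\|_m\lesssim N^An^{-1/m}$, which is at most $\Lambda$ for a suitable polynomial $n$. The maximum of $|w-c|$ over the $n$ endpoints is $\prec\Lambda$. So $\sup_{\partial B_a(x)}|w-c|\prec\Lambda$.

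Let $S$ be the exit time from $B_a(x)$. Nash's bound gives $P^\omega_y(S>Ca^2)\le\frac12$ for all $y$, and hence $E^\omega_yS\lesssim a^2$. The claim follows from $w(y)=E^\omega_y[w(X_S)-\int_0^S\cL w(X_t)dt]$.
\end{proof}

\subsection{Iterative estimate}
The next proposition is the main step of the paper.
\begin{proposition}\label{key}
Let $F$ be tame, $w=GF$, and let $\Theta$ be polynomial. Suppose that $|\Pi(v\nabla\E w)|_2\prec\Theta$ for all $v=G^*f_K(\cdot-x)$ with $K\ge1$ polynomial. Then $\sup_{B_N(x)}|w-\E w|\prec\Theta$.
\end{proposition}
\begin{proof}
Put $\tilde w=w-\E w$. Suppose that $\tilde w(x)\prec\Lambda$ for all $x$, where $\Lambda\ge\Theta$ is polynomial. By \eqref{tame}, this holds for some $\Lambda$, and $|\nabla\E w|\lesssim N^A$. Lemma \ref{maxp} with $c=\E w(x)$ and a small polynomial $a$ gives
\begin{equation}\label{locsup}
\sup_{B_a(x)}|\tilde w|\prec\Lambda .
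\end{equation}
By \eqref{swap} and Lemmas \ref{apriori} and \ref{weight},
\[
|\Pi(v\nabla w)|_2\le|\Pi(v\nabla\E w)|_2+|\tilde w\nabla v|_2\prec\Theta+N^{-1/2}\Lambda .
\]
So \eqref{poin} gives $\tilde w_{\le K}(x)\prec\Theta+N^{-1/2}\Lambda$ for every polynomial $K$. Given $m$, \eqref{tame} provides a polynomial $K$ with $\|\tilde w_{>K}(x)\|_m\le\Theta$. We may therefore replace $\Lambda$ by $\Theta+N^{-1/2}\Lambda$. After a bounded number of steps we reach $\Lambda=\Theta$. Finally, cover $B_N(x)$ by polynomially many balls and use \eqref{locsup}.
\end{proof}

\begin{proposition}\label{waves}
Let $s\ge\mu$ be polynomial. For polynomial $|k|$,
\begin{equation}\label{theta}
\sup_{B_{NL_s}(x)}|\theta_{k,s}|\prec|k|L_s/N .
\end{equation}
Moreover $D(\mu)\asymp N$, and for $0<|k|\le N^A$,
\begin{equation}\label{sigma}
D(s)-D(\mu)\prec N^{-1},\qquad |k|^{-2}\Sigma_s(k)-D(\mu)\prec N^{-1}.
\end{equation}
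\end{proposition}
\begin{proof}
By \eqref{crude}, $F=e_k/g(k)$ is tame. Here $\E w=e_k$ and $|v\nabla e_k|_2\prec|k|/N$, so Proposition \ref{key} gives \eqref{theta}.

By \eqref{der}, $\partial_s\Sigma_s(k)\prec|k|^2/(sN)$. Hence, for polynomial $|k|$ and any $A'$, the function $s\mapsto|k|^{-2}\Sigma_s(k)$ varies by $O_\prec(1/N)$ on $[\mu,N^{A'}]$. Taking $|k|=N^{-10}$ and using \eqref{taylor} gives the bound on $D(s)$. For $N^{-10}\le|k|\le N^A$, the bound on $\Sigma_s$ follows from \eqref{taylor} at $s=N^{A'}$ with $A'$ large. For smaller $k$ it follows from \eqref{taylor} directly. Finally, \eqref{H} at $|p|=N\sqrt\mu$ now shows that $D(\mu)\asymp N$.
\end{proof}

In the rest of this section, $D$ is any number with $D-D(\mu)\prec1/N$. We set
\[
R_s=(s-D\Delta)^{-1},\qquad r_s(k)=(s+D|k|^2)^{-1},\qquad R=R_\mu,\qquad r=r_\mu .
\]
Then $r(k)\asymp N^{-1}\langle k\rangle^{-2}$, and for $|k|\le N^A$,
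\begin{equation}\label{gr}
g_s(k)=r_s(k)\big(1+O_\prec(N^{-2})\big).
\end{equation}

\subsection{The Green function and a Lipschitz estimate}
\begin{proposition}\label{green}
For every $\eta\in(0,1)$, the probability $P^\omega_x(\sup_{t\le T}|X_t-x|>N^\eta)$ is negligible. For polynomial $s\ge\mu$,
\begin{equation}\label{L2}
\|(G_s-R_s)(x,\cdot)\|_{L^2(B_{N^\eta L_s}(x))}\prec N^{\eta-2}L_s,\qquad \cE_s(x):=s\,|(G_s-R_s)(x,\cdot)|_1\prec N^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
We may take $x=0$ and $s=\mu$. Choose a constant $c>0$ such that $\mu g(k)\ge0.99$ for $k\in\{(c,0),(0,c)\}$. By \eqref{theta}, outside an event of negligible probability,
\[
E^\omega_y[1-\cos k\cdot(X_T-y)]\le0.02\qquad\text{for both $k$ and all }y\in B_N .
\]
Start from $y\in B_{N/2}$ and consider the square with center $y$ and half-side $\pi/c$. Suppose that $X$ leaves it before $T$ through a side orthogonal to $k$. By the strong Markov property, the conditional expectation of $1-\cos k\cdot(X_T-y)$ is then at least $1$. So the square is left before $T$ with probability at most $0.04$. Iterating this bound of order $N^\eta$ times proves the first claim.

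Let $F=f_K(\cdot-y)$ with $K$ polynomial, and let $w=GF$. By \eqref{gr}, $|\E w|_\infty\prec N^{-1}$ and $|\nabla\E w|_2\prec N^{-1}$. By \eqref{swap}, Proposition \ref{key} applies with $\Theta=N^{-3/2}$. Hence $w(x)\prec N^{-1}$ for all $x$. By symmetry, the functions $v$ of that proposition obey the same bound. Minkowski's inequality now gives $|v\nabla\E w|_2\prec N^{-2}$. A second application of the proposition, together with \eqref{gr}, yields
\[
\big((G-R)(0,\cdot)\big)_{\le K}(y)=(G-R)F(0)\prec N^{-2}.
\]
Take $K=N^4$ and bound the higher frequencies by \eqref{high}. This proves the first estimate in \eqref{L2}. The second follows by the Cauchy--Schwarz inequality, because both kernels have negligible mass outside $B_{N^\eta}$.
\end{proof}

\begin{proposition}\label{lip}
Let $|k|$ and $K\in2^{\mathbb N}$ be polynomial. Then, with $A$ independent of the exponent of $K$,
\[
\sup_{B_{1/K}(x)}|\nabla(\theta_k)_{\le K}|\prec|k|/N,\qquad\sup_{B_{1/K}(x)}|(\theta_k)_{>K}|\prec N^A/K .
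\]
\end{proposition}
\begin{proof}
Write $\theta=\theta_k$, $u=e_k+\theta$ and $a=1/K$. Suppose that
\begin{equation}\label{ind}
u(y)-u(x)\prec\Lambda(|x-y|+a)\qquad\text{for all }x,y,
\end{equation}
with a polynomial $\Lambda\ge|k|$. This holds for some $\Lambda$, since $u$ is polynomially bounded.

Let $J\in2^{\mathbb N}$ be polynomial and $s=\mu+DJ^2$, so that $L_s\asymp1/J$. Since $(s-\cL)u=(s-\mu)u+e_k/g(k)$, we have
\[
\big(1-(s-\mu)R_s\big)\theta=Y-\E Y,\qquad Y=(G_s-R_s)\big((s-\mu)u+e_k/g(k)\big).
\]
The operator $G_s-R_s$ annihilates constants. So Proposition \ref{green}, \eqref{ind} and the Cauchy--Schwarz inequality give $s(G_s-R_s)u(x)\prec N^{-1}\Lambda(J^{-1}+a)$. The centered part of the other term of $Y$ is $\theta_{k,s}\,g_s(k)/g(k)\prec|k|/(NJ)$. Thus $Y-\E Y\prec N^{-1}\Lambda(J^{-1}+a)$.

The block $\theta_{\le2J}-\theta_{\le J}$ is obtained from $Y-\E Y$ by the Fourier multiplier
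\[
\big(\hat f(p/2J)-\hat f(p/J)\big)\frac{s+D|p|^2}{\mu+D|p|^2}.
\]
Its kernel has $L^1$ norm $O(1)$, and the gradient of the kernel has $L^1$ norm $O(J)$. We sum over $J$, using \eqref{theta} for $\nabla\theta_{\le1}$. For each fixed moment, \eqref{tame} allows us to stop the sum at a polynomial frequency. We obtain
\begin{equation}\label{blocks}
\nabla\theta_{\le K}(x)\prec\Lambda/N,\qquad\theta_{>K}(x)\prec\Lambda a/N .
\end{equation}
So \eqref{ind} holds with $|k|+\Lambda/N$ in place of $\Lambda$. By iteration, \eqref{ind} and \eqref{blocks} hold with $\Lambda=|k|$.

The first claim follows, because $\nabla\theta_{\le K}=f_{2K}*\nabla\theta_{\le K}$. Next, Lemma \ref{maxp} with $c=u(x)$ gives $\sup_{B_a(x)}|\theta-\theta(x)|\prec|k|a+N^Aa^2$. By \eqref{ind}, also $\sup_{B_a(x)}|\theta_{\le K}-\theta(x)|\prec|k|a$. This proves the second claim.
\end{proof}

\subsection{The first two Wiener chaoses}
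Write $b=\int i(q^\circ)^\perp e_q\,\cW(dq)$, where $\cW$ is a Hermitian Gaussian measure with control measure $\hV_\eps(q)dq$. Then $\cA=\int\cA_q\,\cW(dq)$ with $\cA_q=e_q\,q^\circ\times(-i\nabla)$. Define $\theta^1_k=R\cA e_k$ and $\theta_k^2=R\cA\theta^1_k-\E R\cA\theta^1_k$. These fields have type $k$, and
\begin{align}
\theta^1_k(0)&=\int(q^\circ\times k)\,r(k+q)\,\cW(dq),\notag\\
\theta^2_k(0)&=\iint(q^\circ\times k)\,r(k+q)\,\big(p^\circ\times(k+q)\big)\,r(k+q+p):\!\cW(dq)\cW(dp)\!:.\label{th2}
\end{align}
Using $|p^\circ\times l|\le\min(|l|,|l+p|)$ and $\log(2+1/\eps)\lesssim N^2$, we get for $j=1,2$ and polynomial $K$
\begin{equation}\label{expl}
\|\theta^j_k\|_2\lesssim|k|N^{-j},\qquad\|\nabla\theta_k^j\|_2\lesssim|k|,\qquad\|\nabla(\theta^1_k)_{\le K}\|_2\prec|k|/N .
\end{equation}

\begin{proposition}\label{chaos}
For polynomial $|k|$,
\[
\|\theta_k-\theta_k^1\|_2\prec|k|N^{-2},\qquad\|\theta_k-\theta^1_k-\theta_k^2\|_2\prec|k|N^{-3}.
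\]
\end{proposition}
\begin{proof}
All these fields have polynomially bounded gradients in $L^2(\mathbb P)$. It is therefore enough to estimate their integrals against $f_K$ for polynomial $K$. Let $v=G^*f_K$, $v^0=Rf_K$ and $v^1=-R\cA Rf_K$. The variations in $b$ of $\int f_K\theta_k$, $\int f_K\theta_k^1$ and $\int f_K\theta_k^2$ are
\[
J=v\nabla(e_k+\theta_k),\qquad J^1=v^0\nabla e_k,\qquad J^2=v^1\nabla e_k+v^0\nabla\theta_k^1 .
\]
By the Poincar\'e inequality, it suffices to bound $\Pi(J-J^1)$ and $\Pi(J-J^1-J^2)$ in the norm $[h]:=\||h|_2\|_2$.

An operator $U$ with a stationary kernel satisfies $[Uf_K]^2=(2\pi)^{-2}\int|\hat f_K(p)|^2\|Ue_p\|_2^2\,dp$. In such integrals the region $|p|\le N^{-10}$ can be discarded. From \eqref{theta} and \eqref{gr} we get $[v-v^0]\prec N^{-2}$. Next, by \eqref{swap},
\[
\Pi(h\nabla\theta_k)=\Pi\big(h\nabla(\theta_k)_{\le K'}\big)-\Pi\big((\theta_k)_{>K'}\nabla h\big).
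\]
Take $h=v$ or $h=v-v^0$, and a large polynomial $K'$. Proposition \ref{lip} and Lemma \ref{weight} give
\[
[\Pi(v\nabla\theta_k)]\prec|k|N^{-2},\qquad[\Pi((v-v^0)\nabla\theta_k)]\prec|k|N^{-3}.
\]
Since $J-J^1=(v-v^0)\nabla e_k+v\nabla\theta_k$, the first estimate follows. Combined with \eqref{gr}, it implies
\begin{equation}\label{rem}
\int_{|p|\le K}\|(G-R-R\cA R)e_p\|_2^2\,dp\prec N^{-6}.
\end{equation}
The same bound for $-b$ gives $[v-v^0-v^1]\prec N^{-3}$. Up to a gradient,
\[
J-J^1-J^2=(v-v^0-v^1)\nabla e_k+(v-v^0)\nabla\theta_k-(\theta_k-\theta^1_k)\nabla v^0 .
\]
As $|\nabla v^0|_2\prec N^{-1}$, each term contributes $O_\prec(|k|N^{-3})$.
\end{proof}

Let $\phi_\mu(x)=G_\mu b(x)=E^\omega_x[X_T-x]$. By \eqref{ito}, we have $\theta_k(0)=ik\cdot\phi_\mu(0)+O(N|k|^2)$ in $L^2(\mathbb P)$ for $|k|=N^{-10}$. Similarly $\theta^1_k(0)=ik\cdot Rb(0)+O(|k|^2)$. Proposition \ref{chaos} and \eqref{expl} therefore give
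\begin{equation}\label{phi}
\|\phi_\mu-Rb\|_2\lesssim N^{-2},\qquad\|\phi_\mu\|_2\lesssim N^{-1}.
\end{equation}

\section{The diffusion coefficient}\label{S4}
We first derive a differential equation for $D(\mu)$ under \eqref{H}. We then use it to verify \eqref{H}, and finally we pass from the Laplace transform to real time.

\subsection{The flow equation}
We keep the setting of Section \ref{S3}, with $D=D(\mu)$.
\begin{lemma}\label{oneloop}
For polynomial $s\ge\mu$,
\begin{equation}\label{1loop}
sD'(s)=-\frac s2\int\hV_\eps\,r_s^2+O_\prec(N^{-2}).
\end{equation}
If $\eps\lesssim N^{-10}$, $N^{-3}\le|l|\le N^3$ and $z=D|l|^2/\mu$, then
\begin{align}
\|\theta^1_l\|_2^2&=\frac\pi{2D^2}\log(1+z)+O(N^{-3}),\label{t1}\\
\frac{g(l)}{r(l)}&=1-\frac\pi{2D^2}\Big(\frac z{1+z}-\log(1+z)\Big)+O_\prec(N^{-3}).\label{g2}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{der} and Proposition \ref{chaos} applied at $s$, for polynomial $|l|$ we have
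\[
\partial_s\Sigma_s(l)=-\int\hV_\eps(q)(q^\circ\times l)^2r_s(l+q)^2dq+O_\prec\Big(\frac{|l|^2}{sN^2}\Big).
\]
Taking $|l|=N^{-10}$ and using \eqref{taylor} gives \eqref{1loop}.

Since $|1-\hV_\eps(q)|\lesssim\eps|q|$, replacing $\hV_\eps$ by $1$ changes the integral by $O\big(\eps|l|^2(|l|+\sqrt{s/N})/(sN)\big)$. Lemma \ref{A1} then gives \eqref{t1}. It also gives, for $\mu\le s\le N^{12}$ and $z_s=D|l|^2/s$,
\[
\partial_s\big(\Sigma_s(l)-D(s)|l|^2\big)=\frac\pi{2D^2}\big(z_s-\log(1+z_s)\big)+O_\prec\Big(\frac{|l|^2}{sN^2}\Big).
\]
At $s=N^{12}$ we have $\Sigma_s(l)-D(s)|l|^2=O(|l|^2N^{-2})$ by \eqref{taylor}. The integral of the explicit term over $s>N^{12}$ obeys the same bound. A primitive of $\log(1+z_s)-z_s$ is $s(1+z_s)\log(1+z_s)$. Hence
\[
\Sigma(l)-D|l|^2=\frac{\pi\mu}{2D^2}\big(z-(1+z)\log(1+z)\big)+O_\prec(|l|^2N^{-2}),
\]
which implies \eqref{g2}.
\end{proof}

\begin{proposition}\label{flow}
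If $\eps\lesssim N^{-10}$, then
\begin{equation}\label{ode}
-\mu D'(\mu)=\frac\pi{2D}-\frac{\pi^2}{4D^3}+O_\prec(N^{-4}).
\end{equation}
\end{proposition}
\begin{proof}
Let $|k|=N^{-10}$. Under $b\mapsto-b$, the field $\theta^1_k$ is odd and $\theta^2_k$ is even. So \eqref{der} and Proposition \ref{chaos} give
\begin{equation}\label{step1}
\partial_\mu\Sigma(k)=\|\theta_k^1\|_2^2-2\operatorname{Re}\E\big[\overline{\theta^1_k}\theta_k\big]+\|\theta_k^2\|_2^2+O_\prec(|k|^2N^{-5}).
\end{equation}

We compute the middle term. Put $l=k+q$. The kernel of the first chaos of $\theta_k(0)$ is its expected derivative, $\E\,G\cA_q(e_k+\theta_k)(0)$. By \eqref{dual}, it equals
\[
g(l)\big(q^\circ\times k+\Gamma(\theta_l^*,\theta_k)\big),\qquad\text{where }\Gamma(\alpha,\beta)=\E[\bar\alpha\,\cA_q\beta].
\]
We may restrict to $N^{-3}\le|l|\le N^3$, since the rest of the kernel of $\theta^1_k$ has norm $O(|k|N^{-4})$.

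The operator $\cA_q$ differentiates along $q^\perp$, so the derivative does not act on $e_q$. Hence, for $\alpha$ of type $l$ and $\beta$ of type $k$, $|\Gamma(\alpha,\beta)|$ is bounded both by $\|\alpha\|_2\|\nabla\beta\|_2$ and by $\|\nabla\alpha\|_2\|\beta\|_2$. Write
\[
\Gamma(\theta^*_l,\theta_k)+\Gamma(\theta^1_l,\theta^1_k)=\Gamma(\theta_l^*+\theta_l^1,\theta_k)-\Gamma(\theta_l^1,\theta_k-\theta^1_k).
\]
On the right, split $\theta_k$ in the first term, and $\theta^1_l$ in the second, at a large polynomial frequency. For the low-frequency part, put the derivative on that part and use Proposition \ref{lip} or \eqref{expl}. For the high-frequency part, put the derivative on the other factor. By Proposition \ref{chaos}, the right side is $O_\prec(|k||l|N^{-3})$. In the same way, $\Gamma(\theta^1_l,\theta^1_k)\prec|k||l|N^{-2}$.

Since $\int r(l)^2|l|\,dl\lesssim N^{-2}$, we may therefore replace the first chaos kernel by
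$g(l)\,q^\circ\times k-r(l)\Gamma(\theta^1_l,\theta^1_k)$.
We evaluate $\Gamma(\theta^1_l,\theta^1_k)$ and the two pairings in $\|\theta^2_k\|_2^2$ by Wick's rule. Then \eqref{step1} becomes
\begin{equation}\label{step2}
\begin{split}
\partial_\mu\Sigma(k)={}&\int_{N^{-3}\le|l|\le N^3}\hV_\eps(q)(q^\circ\times k)^2r(l)^2\Big(1-\frac{2g(l)}{r(l)}+\|\theta_l^1\|_2^2\Big)dq\\
&+\iint\hV_\eps(p)\hV_\eps(q)\,\mathcal K\,r_1r_2r_3(r_1+r_2+r_3)\,dp\,dq+O_\prec(|k|^2N^{-5}).
\end{split}
\end{equation}
Here $r_1=r(k+q)$, $r_2=r(k+p)$, $r_3=r(k+p+q)$, and
\[
\mathcal K=(q^\circ\times k)(p^\circ\times k)\big(p^\circ\times(k+q)\big)\big(q^\circ\times(k+p)\big).
\]
The summand $r_3$ comes from the crossed pairing. The summands $r_1+r_2$ come from $\Gamma$, after symmetrization in $p$ and $q$.

Divide \eqref{step2} by $|k|^2$. By Lemma \ref{oneloop}, the first integral becomes, up to $O_\prec(N^{-5})$,
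\[
\frac\pi{2\mu D}\int_0^\infty\Big(-1+\frac\pi{2D^2}\Big(\frac{2z}{1+z}-\log(1+z)\Big)\Big)\frac{dz}{(1+z)^2}=-\frac\pi{2\mu D}.
\]
For the second integral, let $m$ and $M$ be the minimum and the maximum of $\langle p\rangle,\langle q\rangle,\langle p+q\rangle$. The integrand and its derivative in $|k|$ are $O(N^{-4}m^{-3}M^{-3})$. We may thus set $|k|=0$ and $\hV_\eps=1$, at a cost $O(N^{-4}(|k|+\eps))$. The integral does not depend on the direction of $k$. Averaging over this direction turns $\mathcal K/|k|^2$ into $-\frac12|p||q|\cos\vartheta\sin^2\vartheta$, where $\vartheta$ is the angle between $p$ and $q$. By Lemma \ref{A1}, the integral equals $\pi^2/(4\mu D^3)$. We conclude by \eqref{taylor}, recalling that $\mu=N$.
\end{proof}

\subsection{Removing the hypothesis}
In the rest of this section we use the units in which $\eps=1$. Let $\mu_0=(1+\kappa)^{-20}$. For $\mu\le\mu_0$ we have $\mu\lesssim N^{-20}$. So the mollification length in the units of Section \ref{S3} is $\sqrt{\mu/N}\lesssim N^{-10}$, and \eqref{H} implies \eqref{ode}.

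\begin{proposition}\label{remove}
There is a constant $C_0$ such that \eqref{H} holds for all $\kappa\ge\kappa_0$ and all $\mu>0$.
\end{proposition}
\begin{proof}
First let $\kappa$ be large and $C_0=2$. In this proof $o(1)$ refers to $\kappa\to\infty$, uniformly in the other variables. For $s\ge\mu_0$, \eqref{crude} shows that $\Sigma_s(p)/|p|^2$, $D(s)$ and $N_s$ are all $(1+o(1))\kappa$. Thus \eqref{H} holds at $\mu_0$.

Suppose that \eqref{H} holds at some $\mu\le\mu_0$. On $[\mu,\mu_0]$ we have $-s\partial_sD(s)^2=\pi+o(1)$ by \eqref{ode}, and also $-s\partial_sN_s^2=\pi+o(1)$. Therefore $D(\mu)=(1+o(1))N_\mu$. By \eqref{gr},
\[
g_\mu(p)(\mu+N_\mu|p|^2)=1+o(1)\qquad\text{for }|p|\le2N_\mu\sqrt\mu .
\]
So there is $\kappa_1\ge\kappa_0$ such that, for $\kappa\ge\kappa_1$, \eqref{H} extends by continuity to a neighbourhood of $\mu$. The set of $\mu$ at which \eqref{H} holds is also closed. It is therefore all of $(0,\infty)$.

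For $\kappa\in[\kappa_0,\kappa_1]$, compare with $\kappa_1$. The two symbols $g_s$ are comparable by Lemma \ref{basic}. The two values of $N_s$ are comparable as well, and the one for $\kappa$ is the smaller. So \eqref{H} holds with a larger $C_0$.
\end{proof}
From now on, the results proved under \eqref{H} are unconditional.

\subsection{The limiting diffusivity}
Set
\[
\Psi(\mu)=D(\mu)^2+\pi\log\frac{D(\mu)}\kappa-\kappa^2-\pi\log\frac\kappa\mu .
\]
\begin{lemma}\label{lap}
The limit $\Psi(0)=\lim_{\mu\to0}\Psi(\mu)$ exists and is bounded for $\kappa\ge\kappa_0$. It tends to $\mathfrak c_\infty-\pi(\gamma-1)$ as $\kappa\to\infty$. Moreover, $\Psi(\mu)-\Psi(0)\to0$ as $\kappa/\mu\to\infty$, uniformly in $\kappa\ge\kappa_0$.
\end{lemma}
\begin{proof}
For $\mu\le\mu_0$ and $N$ large, \eqref{ode} gives
\[
-\mu\Psi'(\mu)=\Big(2D+\frac\pi D\Big)\Big(\frac\pi{2D}-\frac{\pi^2}{4D^3}\Big)-\pi+O_\prec(N^{-3})=O_\prec(N^{-3}).
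\]
In this range $-\mu\partial_\mu N^2\gtrsim1$. Hence $\Psi(0)$ exists and $\Psi(\mu)-\Psi(0)\prec N^{-1}$. By \eqref{crude}, $\Psi(0)$ is locally bounded in $\kappa$.

Now let $\kappa$ be large and $\mu_0\le\mu\le\kappa$. For $s\ge\mu_0$ we have $D(s)=\kappa+O(\kappa^{-1}\log\kappa)$, and $D(\kappa^3)=\kappa+O(\kappa^{-3})$. Integrating \eqref{1loop} from $\mu$ to $\kappa^3$ gives
\[
D(\mu)=\kappa+\frac12\int\frac{\hV(q)\,dq}{\mu+\kappa|q|^2}+O_\prec(\kappa^{-2}),
\]
and hence
\[
\Psi(\mu)=\int\frac{\hV(q)\,dq}{\mu/\kappa+|q|^2}+\pi\log\frac\mu\kappa+O_\prec(\kappa^{-1}).
\]
At $\mu=\mu_0$ this identifies the limit of $\Psi(0)$. It also proves the last claim for $\mu>\mu_0$, since in that case $\kappa/\mu\to\infty$ forces $\kappa\to\infty$.
\end{proof}

\begin{lemma}\label{taub}
Let $\mu=1/t$ and $D=D(\mu)$. Then $|\cD-D|\lesssim1/N$, and $D(\cD-D)\to\frac\pi2(\gamma-1)$ as $\tau\to\infty$.
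\end{lemma}
\begin{proof}
Let $M(t)=\frac14\bE|X_t|^2$ and $\Phi_t(x)=E^\omega_x[X_t-x]$. The Markov property and a translation as in \eqref{dual} give
\[
M(t+t')-M(t)-M(t')=-\tfrac12\,\E[\Phi^*_t\cdot\Phi_{t'}].
\]
We have $\|\phi_s\|_2^2\lesssim1/(sN_s)$ for all $s>0$. This follows from \eqref{phi} if $N_s$ is large, and from \eqref{ito} otherwise. With $s=1/t$, the identity $\Phi_t=\phi_s-P_t\phi_s+s\int_0^tP_\sigma\phi_s\,d\sigma$ gives $\|\Phi_t\|_2^2\lesssim t/N_{1/t}$.

Define $y(u)=D\,(\mu M(u/\mu)-Du)$, so that $y(1)=D(\cD-D)$. For $u\le1$ we have $N_\mu^2-N_{\mu/u}^2\le\pi\log(1/u)$. Hence, with $\beta(u)=u^{1/4}+u^{1/2}$,
\begin{equation}\label{add}
|y(u+u')-y(u)-y(u')|\lesssim\beta(u)\beta(u').
\end{equation}
The continuous function $y_0(u)=y(u)-uy(1)$ also satisfies \eqref{add}, and it vanishes at $1$. Thus
\[
|y_0(u+1)-y_0(u)|\lesssim\beta(u),\qquad|y_0(2u)-2y_0(u)|\lesssim\beta(u)^2 .
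\]
These bounds give $\sup_{[0,1]}|y_0|\le\frac12\sup_{[0,1]}|y_0|+C$. Iterating them then gives $|y_0(u)|\lesssim u^{1/2}+u^{3/2}$. On the other hand,
\[
\int_0^\infty e^{-au}y(u)\,du=a^{-2}D\,\big(D(a\mu)-D\big),\qquad a>0 .
\]
The right side vanishes at $a=1$, so $y(1)=O(1)$. This is the first claim.

By \eqref{add}, the functions $y$ are equicontinuous on compact sets, and they have a common polynomial bound. By Lemma \ref{lap}, their Laplace transforms converge to $-\frac\pi2a^{-2}\log a$ as $\tau\to\infty$. This is the Laplace transform of $\frac\pi2u(\log u+\gamma-1)$, so $y$ converges locally uniformly to that function. Take $u=1$.
\end{proof}

Lemmas \ref{lap} and \ref{taub} prove \eqref{main} with $\mathfrak c(\kappa)=\Psi(0)+\pi(\gamma-1)$, together with the stated properties of $\mathfrak c$.

\section{Convergence}\label{S5}
We now transfer the resolvent expansion to the heat kernel, and deduce Theorems \ref{T3} and \ref{T2} and the bound \eqref{qmsd}. We use the units of Section \ref{S3}, with $t=1/\mu=1/N$. Again $D$ is any number with $D-D(\mu)\prec1/N$. By Lemma \ref{taub}, the choice $D=\cD$ is allowed. Let $P^0_\sigma=e^{\sigma D\Delta}$, and let $p^0$ and $p^1$ be defined with $D$ in place of $\cD$. Then $p^1_t$ is the kernel at the origin of $\int_0^tP^0_{t-\sigma}\cA P^0_\sigma\,d\sigma$.

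Since $T\ge t$ with probability $1/e$, the first claim of Proposition \ref{green} also holds with $T$ replaced by $t$. We refer to this as the \emph{tail bound}.

\subsection{The proof of Theorem \ref{T3}}
\begin{proposition}\label{heat}
We have $|p_t-p_t^0|_1\prec N^{-1}$ and $\E|p_t-p^0_t-p_t^1|_1\prec N^{-2}$.
\end{proposition}
By dilation and \eqref{sigma}, each of these bounds then holds at all times in $[t/N,t]$, with the same $D$.
\begin{proof}
\emph{Step 1.} Let $s\ge\mu$ be polynomial and $\cE_s'(x)=s|(G_s-R_s-R_s\cA R_s)(x,\cdot)|_1$. We claim that $\E\cE'_s\prec N^{-2}$. It suffices to take $s=\mu$. Use \eqref{rem} with $K=N^6$, and use \eqref{high} and Lemma \ref{A1} for $|p|>K$. This bounds the kernel by $O_\prec(N^{-3})$ in $L^2(\mathbb P\otimes dy)$. Its mass outside $B_{N^\eta}$ is negligible by Proposition \ref{green} and Lemma \ref{A2}, because $R\cA R(0,\cdot)=\int_0^\infty e^{-\mu\sigma}p^1_\sigma\,d\sigma$. The claim follows by the Cauchy--Schwarz inequality.

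\emph{Step 2.} We show that, given $m$, every sufficiently small polynomial $a$ satisfies
\begin{equation}\label{smooth}
\big\||P^0_ap_{t-a}-p_t|_1\big\|_m\le N^{-2}.
\end{equation}
Let $h\le t$. The quantity $\E|p_{\sigma+h}-p_\sigma|_2^2$ is nonincreasing in $\sigma$. By Plancherel's theorem it is at most a constant times
\[
K^4\bE|X_h|^2+K^{-2}\,\E\big(|\nabla p_{\sigma+h}|_2^2+|\nabla p_\sigma|_2^2\big).
\]
We have $2\kappa\int_{t/4}^\infty|\nabla p_\sigma|_2^2\,d\sigma\le|p_{t/4}|_2^2\lesssim N$. Average over $\sigma\in[t/4,t/2]$, use \eqref{ito} and optimize in $K$. This gives $\E|p_{\sigma+h}-p_\sigma|^2_2\lesssim N^2h^{1/3}$ for $\sigma\ge t/2$.

The function $\bar p=h^{-1}\int_t^{t+h}p_\sigma\,d\sigma$ satisfies $|P^0_a\bar p-\bar p|_2^2\lesssim Da|\nabla\bar p|_2^2\lesssim N^2a/h$. With $h=a^{3/4}$ we get $\E|P^0_ap_{t-a}-p_t|_2^2\lesssim N^2a^{1/4}$. By the tail bound, the expected $L^1$ norm is $O(N^2a^{1/8})$ plus a negligible term. As this norm is at most $2$, \eqref{smooth} follows.

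\emph{Step 3.} Let $|F|\le1$ and $u_\sigma=P^0_\sigma F$. For polynomial $a\le t/2$, put $s=1/a$ and
\[
c_\sigma=(G_s-R_s)(s-D\Delta)u_\sigma,\qquad\sigma\in[a,2a].
\]
Then $|c_\sigma|+a|\partial_\sigma c_\sigma|\lesssim\cE_s$ pointwise, uniformly in $F$. Since $u+c=G_s(s-D\Delta)u$, we have $(\partial_\sigma-\cL)(u+c)=\partial_\sigma c-sc$. Therefore
\begin{equation}\label{duh}
P_{t-a}u_a-P_{t-2a}u_{2a}=P_{t-2a}c_{2a}-P_{t-a}c_a+\int_a^{2a}P_{t-\sigma}(sc_\sigma-\partial_\sigma c_\sigma)\,d\sigma .
\end{equation}
The field $\cE_s$ is stationary, so $P_{t'}\cE_s(0)\prec N^{-1}$ for all $t'$. Evaluate \eqref{duh} at the origin and sum over $a=t/2,t/4,\dots,a_*$, where $a_*$ satisfies \eqref{smooth}. There are $O(\log N)$ terms. Taking the supremum over $F$ gives $|P^0_{a_*}p_{t-a_*}-p^0_t|_1\prec N^{-1}$. This proves the first estimate.

\emph{Step 4.} For $t'\in[t/N,t]$, the first estimate and H\"older's inequality with arbitrarily large $m$,
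\[
\int|p_{t'}-p^0_{t'}|\,\cE_s\le|p_{t'}-p^0_{t'}|_1^{1-1/m}\big((P_{t'}+P^0_{t'})\cE_s^m(0)\big)^{1/m},
\]
show that the left side is $O_\prec(N^{-2})$. The times with $t-\sigma<t/N$ contribute $O_\prec(N^{-2})$ to the integral in \eqref{duh}. So we may replace $P$ by $P^0$ on the right side of \eqref{duh}, at a cost $O_\prec(N^{-2})$ uniformly in $F$.

Next we replace $c_\sigma$ by $c^1_\sigma=R_s\cA u_\sigma$. The difference obeys the bounds for $c_\sigma$ with $\cE'_s$ in place of $\cE_s$. By Step 1, this costs $O_\prec(N^{-2})$ in expectation. After an integration by parts in $\sigma$, the resulting right side equals
\[
\int_a^{2a}P^0_{t-\sigma}(s-D\Delta)c^1_\sigma\,d\sigma=\int_a^{2a}P^0_{t-\sigma}\cA P^0_\sigma F\,d\sigma .
\]
Sum over $a$ as before. By Lemma \ref{A2}, the missing interval $[0,a_*]$ contributes $O(\sqrt{a_*/t})$. Taking $a_*$ small proves the second estimate.
\end{proof}

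Proposition \ref{heat} with $D=\cD$ gives the two bounds of Theorem \ref{T3}. As $\tau\to\infty$, \eqref{main} gives $\cD/N\to1$, and $\eps^2/\ell^2=\kappa/(\cD\tau)\to0$. The remaining claims therefore follow from Lemma \ref{A2}. \qed

\subsection{The proof of Theorem \ref{T2}}
Take $D=\cD$, so that $Dt\asymp1$, and let $n=\lceil N^{2/3}\rceil$. The stationary field $Y(x)=|(P_{t/n}-P^0_{t/n})(x,\cdot)|_1$ is $O_\prec(1/N)$ by Proposition \ref{heat}. Compare the quenched law of $(X_{jt/n})_{j\le n}$ with the corresponding law for the Brownian motion generated by $D\Delta$. Exchanging one transition at a time bounds their total variation distance by
\[
\sum_{j<n}P^0_{jt/n}Y(0)\prec n/N .
\]
Apply the tail bound at time $t/n$ and use the stationarity of the environment process. It follows that, with negligible quenched probability, $X$ moves by more than $N^\eta n^{-1/2}$ within one of the $n$ time intervals. The same is true for the Brownian motion. So the two paths can be coupled to stay within distance $2N^\eta n^{-1/2}$, except with probability $O_\prec(n/N)$. Hence $d\prec N^{-1/3}$. \qed

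\subsection{The quenched second moment}
It remains to prove \eqref{qmsd}. Let $\zeta(x)=E^\omega_x|X_T-x|^2$ and $Y=2x\cdot\phi_\mu+\zeta$. Then $\mu G|x|^2=|x|^2+Y$, so that $\cL(|x|^2+Y)=\mu Y$ and
\[
E^\omega|X_t|^2=Y(0)-P_tY(0)+\mu\int_0^tP_\sigma Y(0)\,d\sigma .
\]
For $\sigma\le t$ we have $\bE|X_\sigma|^2\lesssim1$. This follows from \eqref{ito} if $\sigma\le t/N$, and from Lemma \ref{taub} otherwise. By \eqref{phi}, $\|P_\sigma(x\cdot\phi_\mu)(0)\|_1\lesssim N^{-1}$, which is sufficient for $\sigma\le t/N$. Since $t=1/N$, it is now enough to show that
\begin{equation}\label{last}
\|P_\sigma(x\cdot\phi_\mu)(0)\|_1\lesssim N^{-2}\quad(t/N\le\sigma\le t),\qquad\|\zeta-\E\zeta\|_2\lesssim N^{-2}.
\end{equation}

In the first bound, \eqref{phi} allows us to replace $\phi_\mu$ by $Rb$. We split $p_\sigma$ into $p^0_\sigma$, $p^1_\sigma$ and a remainder. The integral $\int p^0_\sigma\,x\cdot Rb$ vanishes, because $xp^0_\sigma$ is a gradient and $Rb$ is divergence-free. By Lemma \ref{A2}, $\E\int|p^1_\sigma||x||Rb|\lesssim N^{-2}$. The remainder contributes $O_\prec(N^{-3})$ in expectation, by Proposition \ref{heat}, the tail bound and the Gaussian estimate $\sup_{B_N}|Rb|\prec N^{-1}$.

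For the second bound, let $\chi\in C_c^\infty$ be radial and equal to $1$ on $B_1$. Fix $\eta=\frac1{10}$ and write $\chi(\cdot/N^\eta)=\int\varphi(k)e_k\,dk$. Then $\varphi$ is radial, $|\varphi|_1\lesssim1$ and $|\Delta\varphi|_1\lesssim N^{2\eta}$. By Proposition \ref{green} and \eqref{ito}, $\zeta(0)$ differs negligibly from $\mu GF(0)$, where $F=|x|^2\chi(x/N^\eta)=-\int\Delta\varphi(k)e_k\,dk$. Proposition \ref{chaos} and \eqref{gr} give, in $L^2(\mathbb P)$,
\[
\zeta(0)-\E\zeta=-\mu\int\Delta\varphi(k)\,r(k)\big(\theta^1_k(0)+\theta^2_k(0)\big)\,dk+O(N^{3\eta-3}).
\]
The term with $\theta^1_k$ vanishes, since its integrand is odd under the reflection of $k$ in the line $\R q$. In the other term we move $\Delta$ onto $\mu r(k)\theta^2_k(0)$. By \eqref{th2}, the second derivatives in $k$ of its kernel are $O(N^{-2}\langle k+q\rangle^{-3/2}\langle k+q+p\rangle^{-3/2})$. This term is therefore $O(N^{-2})$ in $L^2(\mathbb P)$. This proves \eqref{last} and completes the proof of Theorem \ref{T1}. \qed

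\appendix
\section{Explicit integrals}
\begin{lemma}\label{A1}
Let $s,D>0$ and $r(q)=(s+D|q|^2)^{-1}$. Put $r_1=r(q)$, $r_2=r(p)$ and $r_3=r(p+q)$, and let $\vartheta$ be the angle between $p$ and $q$. Then
\begin{gather*}
\int(q^\circ\times k)^2r(k+q)^2dq=\frac\pi{2D^2}\log\Big(1+\frac{D|k|^2}s\Big),\\
-\frac12\iint|p||q|\cos\vartheta\sin^2\vartheta\;r_1r_2r_3(r_1+r_2+r_3)\,dp\,dq=\frac{\pi^2}{4sD^3}.
\end{gather*}
\end{lemma}
\begin{proof}
By scaling, take $s=D=1$. With $l=k+q$, the average of $(l\times k)^2/|l-k|^2$ over the direction of $l$ is $\frac12\min(|l|^2,|k|^2)$. So the first integral is $\frac\pi2\int_0^\infty\min(y,|k|^2)(1+y)^{-2}dy=\frac\pi2\log(1+|k|^2)$.

In the second integral put $|q|=y$ and $|p|=xy$, so that $|p||q|\,dp\,dq=2\pi x^2y^5\,dx\,dy\,d\vartheta$. Since $\partial_y(y^6r_1r_2r_3)=2y^5r_1r_2r_3(r_1+r_2+r_3)$, the integral over $y$ equals $[2x^2(1+x^2+2x\cos\vartheta)]^{-1}$. Also $\int_0^\infty(1+x^2+2x\cos\vartheta)^{-1}dx=\vartheta/\sin\vartheta$. We are left with $-\frac\pi2\int_{-\pi}^\pi\vartheta\sin\vartheta\cos\vartheta\,d\vartheta=\pi^2/4$.
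\end{proof}

\begin{lemma}\label{A2}
Let $D>0$, $0<a\le t$ and $\ell=\sqrt{Dt}$. Let $p^1_{t,a}$ be the kernel at the origin of $\int_0^aP^0_{t-\sigma}\cA P^0_\sigma\,d\sigma$, so that $p^1_t=p^1_{t,t}$. Then
\[
\|p^1_{t,a}(y)\|_2\lesssim\frac{\sqrt{a/t}}{D\ell^2}\,e^{-c|y|^2/\ell^2}.
\]
As $\eps/\ell\to0$, the field $D\ell^2p^1_t(\ell\,\cdot)$ converges in law in $L^1(\R^2)$ to $Z_1$. Its expected $L^1$ norm converges to $\E|Z_1|_1\in(0,\infty)$.
\end{lemma}
\begin{proof}
By scaling, $y\mapsto D\ell^2p^1_{t,a}(\ell y)$ has the law of
\[
y\mapsto\int_0^{a/t}\!\!\int\omega^{\eps/\ell}\cdot J_{\sigma,y}\,dx\,d\sigma,\qquad J_{\sigma,y}=\Pi\big(h_{1-\sigma}\nabla h_\sigma(\cdot-y)\big).
\]
We estimate $J_{\sigma,y}$ directly for $\sigma\ge\frac12$, and after using \eqref{swap} for $\sigma<\frac12$. This gives $|J_{\sigma,y}|_2\lesssim(\sigma(1-\sigma))^{-1/2}e^{-c|y|^2}$, and the stated bound follows. The same formula with $a=t$ and with $\nabla^\perp\xi$ in place of $\omega^{\eps/\ell}$ is Duhamel's formula for $Z_1$. By dominated convergence, the mollified expression tends to $Z_1$ in $L^1(\mathbb P\otimes dy)$. Finally $Z_1\ne0$, because $\int yZ_1(y)dy=\int_0^1h_\sigma*\nabla^\perp\xi(0)\,d\sigma$ is a nondegenerate Gaussian vector.
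\end{proof}

\begin{thebibliography}{CMOW22}
\bibitem[ABK24]{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
\bibitem[AL87]{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem[BB07]{BB} N. Berger and M. Biskup. Quenched invariance principle for simple random walk on percolation clusters. \emph{Probab. Theory Related Fields} 137, 2007.
\bibitem[BDH25]{BDH} A. Black, R. Drogin and F. Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, 2025.
\bibitem[Bog98]{Bog} V. I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem[CET23]{CET} G. Cannizzaro, D. Erhard and F. Toninelli. Weak coupling limit of the anisotropic KPZ equation. \emph{Duke Math. J.} 172, 2023.
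\bibitem[CHT22]{CHT} G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.} 50, 2022.
\bibitem[CLMS93]{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes. Compensated compactness and Hardy spaces. \emph{J. Math. Pures Appl.} 72, 1993.
\bibitem[CMOW22]{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.
\bibitem[EKY13]{EKY} L. Erd\H{o}s, A. Knowles and H.-T. Yau. Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14, 2013.
\bibitem[GO11]{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem[HK88]{HK} J. Honkonen and E. Karjalainen. Diffusion in a random medium with long-range correlations. \emph{J. Phys. A} 21, 1988.
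\bibitem[MOW25]{MOW} P. Morfe, F. Otto and C. Wagner. A critical drift-diffusion equation: intermittent behavior via geometric Brownian motion on $\mathbf{SL}(n)$. arXiv:2511.15473.
\bibitem[Nas58]{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.
\bibitem[TV12]{TV} B. T\'oth and B. Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.} 147, 2012.
\bibitem[Wen69]{Wente} H. Wente. An existence theorem for surfaces of constant mean curvature. \emph{J. Math. Anal. Appl.} 26, 1969.
\bibitem[YY24]{YY} H. Yang and Z. Yang. Weak coupling limit of a Brownian particle in the curl of the 2D GFF. arXiv:2405.05778.
\end{thebibliography}

\end{document}
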